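\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\bbH}{\mathbb H}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bs}{\backslash}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\lipvol}[1]{\norm{#1}_{\mathrm{Lip}}}
\newcommand{\Hcb}{H_{\mathrm{cb}}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sd}{sd}
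\DeclareMathOperator{\ret}{ret}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{strategy}[theorem]{Strategy}
\numberwithin{equation}{section}

\title[Simplicial volume of locally symmetric spaces]{Simplicial volume of locally symmetric spaces of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C23; Secondary 53C35, 22E41}

\begin{document}

\begin{abstract}
We determine the simplicial volume of every locally symmetric space of non-compact type and finite volume in terms of the proportionality constant of its compact forms. L\"oh and Sauer proved the proportionality principle in $\bbQ$-rank~$1$ for amenable cusp groups, and vanishing in $\bbQ$-rank at least~$3$. We show that the proportionality principle holds, with no further hypothesis, in $\bbQ$-rank~$1$ and~$2$. In particular, the product of two once-punctured tori has simplicial volume~$6$. The proof combines a percolation argument on trees with a vanishing theorem: the continuous bounded cohomology of a semi-simple Lie group is zero above the dimension of its symmetric space.
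\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Simplicial volume}
Let $M$ be an oriented, connected manifold without boundary. Gromov's \emph{simplicial volume} $\norm M$ is the infimum of the $\ell^1$-norms $\abs z_1$ of the locally finite real fundamental cycles~$z$ of~$M$~\cite{gromov}. If $M$ is Riemannian and one admits only cycles whose simplices have a common Lipschitz constant, one obtains the \emph{Lipschitz simplicial volume} $\lipvol M\ge\norm M$. Both are multiplicative under finite coverings, and this extends them to non-orientable manifolds.

\begin{setup}\label{setup}
Let $X$ be a symmetric space of non-compact type and dimension~$n$, let $G$ be the identity component of its isometry group, and let $M=\Gamma\bs X$ be a manifold of finite volume. A finite cover of $M$ is a product of irreducible factors, each of which has real rank one or, by Margulis' theorem, is arithmetic. We write $\rk_\bbQ M$ for the sum of the $\bbQ$-ranks of the factors. A factor of real rank one counts $0$ if it is compact and $1$ otherwise.
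\end{setup}

There is a closed manifold $N$ covered by $X$~\cite{borel}. The ratio $\nu(X)=\norm N/\vol(N)$ depends only on $X$~\cite{gromov} and is positive~\cite{lafont}. L\"oh and Sauer~\cite[Theorem~1.5]{LS2} proved that
\begin{equation}\label{eq:lip}
\lipvol M=\nu(X)\cdot\vol(M).
\end{equation}
The problem is thus to compare $\norm M$ with $\lipvol M$.

\subsection{Earlier work}
L\"oh and Sauer~\cite{LS1} showed that $\norm M=\lipvol M$ if $\rk_\bbQ M=1$ and the cusp groups are amenable, as for Hilbert modular varieties. Bucher, Kim and Kim~\cite{BKK} obtained this equality in $\bbQ$-rank~$1$ when $X$ is a product of real hyperbolic spaces. Kim and Kim proved the weaker statement $\norm M>0$ in $\bbQ$-rank~$1$ in two cases: when $X$ is a product of rank one spaces~\cite{KK1}, and when $X$ has no factor associated with $\SL_2(\bbR)$, $\SL_2(\mathbb C)$, $\SL_3(\bbR)$, $\SL_4(\bbR)$ or $\mathrm{Sp}_4(\bbR)$~\cite{KK2}.

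In the other direction, $\norm M=0$ for arithmetic lattices of $\bbQ$-rank at least~$3$ \cite[Theorem~1.1]{LS2}. The preprint version of~\cite{LS1} announced vanishing from $\bbQ$-rank~$2$ on. The later papers~\cite{LS2,KK2}, however, list $\bbQ$-rank~$2$ as open. This includes products of two punctured surfaces, which are not covered by Gromov's vanishing theorem for products of three open manifolds~\cite[p.~59]{gromov}.

\subsection{The main result}
We settle all remaining cases.

\begin{theorem}\label{thm:main}
In Setup~\ref{setup},
\[
\norm M=
\begin{cases}
\lipvol M=\nu(X)\cdot\vol(M)>0&\text{if }\rk_\bbQ M\le2,\\
0&\text{if }\rk_\bbQ M\ge3.
\end{cases}
\]
\end{theorem}

The first line is the new one. It applies, for instance, to the torsion-free subgroups of finite index in $\SL_3(\bbZ)$ and $\mathrm{Sp}_4(\bbZ)$. The second line is due to L\"oh and Sauer; we include a short proof that covers non-arithmetic factors as well. For amenable cusp groups, \cite{LS1} also identifies $\norm M$ with the relative simplicial volume of the compactification of~$M$. We make no claim about that invariant.

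Bucher-Karlsson computed $\nu(\bbH^2\times\bbH^2)=3/(2\pi^2)$~\cite{bucherH2}. With the Gau\ss--Bonnet formula this gives:

\begin{corollary}
If $S$ and $S'$ are hyperbolic surfaces of finite area, closed or not, then $\norm{S\times S'}=6\,\chi(S)\chi(S')$.
\end{corollary}

Gromov's inequality $\norm N\le(n-1)^nn!\vol(N)$ for complete $n$-manifolds with $\mathrm{Ric}\ge-(n-1)$~\cite{gromov} yields a degree theorem without Lipschitz hypothesis.

\begin{corollary}
Let $M$ be oriented with $\rk_\bbQ M\le2$, and let $N$ be a complete oriented $n$-manifold with $\mathrm{Ric}\ge-(n-1)$. Every proper continuous map $f\colon N\to M$ satisfies
\[\abs{\deg f}\cdot\nu(X)\vol(M)\le(n-1)^nn!\vol(N).\]
In particular, $M$ has positive minimal volume.
\end{corollary}

As in~\cite{BKK}, the lower bound for $\norm M$ comes from evaluating a bounded volume cocycle on locally finite cycles.

\begin{strategy}\hfill
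\begin{itemize}
\item A bounded volume cocycle takes the value $\vol(M)$ on Lipschitz fundamental cycles of finite norm.
\item Any other fundamental cycle of finite norm differs from these by a finite boundary and an $\ell^1$-cycle in the ends of~$M$. We have to show that the cocycle vanishes on such $\ell^1$-cycles.
\item In $\bbQ$-rank~$1$ the ends are governed by proper parabolic subgroups, on which the cocycle has a bounded primitive by Theorem~\ref{thm:cb}.
\item In $\bbQ$-rank~$2$ the fundamental group of the end acts on a tree, the universal cover of the rational Tits building. Theorems~\ref{thm:cb} and~\ref{thm:tree} show that, up to a bounded coboundary, the cocycle is a bounded pointwise limit of bounded coboundaries.
\end{itemize}
\end{strategy}

\subsection{Bounded cohomology above the dimension}
The following theorem replaces the amenability hypothesis of~\cite{LS1}. It is proved in Section~\ref{sec:cb}, after a review of singular flats in Section~\ref{sec:review}.

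\begin{theorem}\label{thm:cb}
Let $G$ be a connected semi-simple Lie group with finite centre and symmetric space~$X$. Then $\Hcb^m(G;\bbR)=0$ for all $m>\dim X$.
\end{theorem}

The range is sharp, since the volume class is bounded. The statement is the part above the dimension of Monod's conjecture that $\Hcb^*(G;\bbR)$ agrees with continuous cohomology~\cite[Problem~A]{monodICM}. For $\SL_2(\bbR)$, vanishing was known in degree~$3$ by Burger and Monod~\cite{BuMo} and in degree~$4$ by Hartnick and Ott~\cite{HO}, who construct primitives by solving differential equations; see also~\cite{ott}.

The idea of restricting cocycles to tuples that lie in a common flat is due to Bucher and Monod~\cite{BM}. Monod~\cite{flatmates} carried it out for Euclidean buildings and deduced vanishing for algebraic groups over non-Archimedean local fields. Our Lemma~\ref{lem:flatmates} is a coarse version of his flatmate theorem and uses his support control argument. In a symmetric space a tuple is only close to a flat, and this flat can be moved continuously. The rest of Section~\ref{sec:cb} deals with that difficulty.

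\subsection{Approximating chains on trees}
Let $T$ be a simplicial tree with edge set~$\cE$. Let $A_p$ be the space of finite real combinations of alternating $(p+1)$-tuples of edges, with the $\ell^1$-norm and the usual boundary operator. A tuple is a \emph{star} if its edges have a common vertex.

\begin{theorem}\label{thm:tree}
For $0<s\le1$ there are $\operatorname{Aut}(T)$-equivariant linear maps $\Phi_s\colon A_3\to A_3$ and $\Psi_s\colon A_p\to A_{p+1}$, $p=2,3$, such that:
\begin{enumerate}
\item $\norm{\Phi_s}\le1$, and $\Phi_s\sigma\to\sigma$ as $s\to0$ for every tuple~$\sigma$;
\item the image of $\Phi_1$ is spanned by stars;
\item $\Phi_s-\Phi_1=\partial\Psi_s+\Psi_s\partial$, and $\norm{\Psi_s}\le4\log(1/s)$.
\end{enumerate}
\end{theorem}

This is proved in Section~\ref{sec:tree}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:main}.

\section{Proof of Theorem~\ref{thm:tree}}\label{sec:tree}

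We identify each edge with its midpoint.

\medskip\noindent\emph{Cutting the tree.}
For $\Pi\subset\cE$, a \emph{block} is the closure of a component of $T\setminus\Pi$. The nearest point projection $\pi_B$ to a block $B$ maps $\cE$ to~$\cE$. On $A_p$ with $p\ge1$ put
\[\kappa_\Pi=\sum_B\pi_B.\]
Only blocks that meet the convex hull of a tuple $\sigma$ in more than a point contribute to $\kappa_\Pi\sigma$. So the sum is finite and depends only on the part of $\Pi$ in this hull. The map $\kappa_\Pi$ commutes with $\partial\colon A_p\to A_{p-1}$ for $p\ge2$. Writing $\kappa_e=\kappa_{\{e\}}$, we have $\kappa_e\kappa_\Pi=\kappa_{\Pi\cup\{e\}}$.

Let $\sigma=(e_0,\dots,e_p)$ with $p\ge2$, and let $w$ be the median of $e_0,e_1,e_2$. If $w\notin B\setminus\Pi$, then $w$ lies in a closed half-tree that $\pi_B$ collapses to a point. This half-tree contains two of $e_0,e_1,e_2$, so $\pi_B\sigma=0$. Hence at most one block contributes, and $\norm{\kappa_\Pi}\le1$ on~$A_p$.

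\medskip\noindent\emph{A homotopy.}
Let $e*{}$ denote insertion of $e$ as first entry. On $A_p$ with $p\geq 2$ put
\[\Theta\sigma=\sum_{e\in\cE}e*(\sigma-\kappa_e\sigma).\]
Then $\partial\Theta+\Theta\partial=\sum_e(1-\kappa_e)$ on~$A_3$. Say that $e$ \emph{separates} $\sigma$ if both components of $T\setminus\{e\}$ contain entries of~$\sigma$. If it does not, then $\kappa_e\sigma=\sigma$. If it does, then $e*\kappa_e\sigma=0$, because $e$ occurs in both terms of $\kappa_e\sigma$. So $\abs{\Theta\sigma}_1$ is at most the number of separating midpoints.

\medskip\noindent\emph{Random cuts.}
Let $\Pi$ contain each edge independently with probability~$s$, and put $\Phi_s=\bbE\,\kappa_\Pi$. Properties (1) and (2) follow from what was said above.

Let $p\in\{2,3\}$. A midpoint $e$ separating $\kappa_\Pi\sigma$ lies on one of the $p+1$ segments $[w,e_i]$, and $[w,e]$ misses~$\Pi$. Therefore
\begin{equation}\label{eq:expect}
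\abs{\Theta\Phi_s\sigma}_1\le(p+1)\sum_{j\ge1}(1-s)^j\le4\,\frac{1-s}s.
\end{equation}
The chain $\Phi_s\sigma$ is a polynomial in~$s$. Differentiating the product measure (Russo's formula) gives, on $A_3$ and for $s<1$,
\[
\frac{d}{ds}\Phi_s=\sum_e\bbE\bigl(\kappa_{\Pi\cup\{e\}}-\kappa_{\Pi\setminus\{e\}}\bigr)
=\frac1{1-s}\sum_e(\kappa_e-1)\Phi_s
=-\frac{\partial\Theta\Phi_s+\Theta\Phi_s\partial}{1-s}.
\]
By~\eqref{eq:expect}, the maps $\Psi_s=\int_s^1(1-t)^{-1}\Theta\Phi_t\,dt$ satisfy~(3).\qed

\section{Review of singular flats}\label{sec:review}

Let $X$ and $G$ be as in Setup~\ref{setup}, and let $r$ be the rank of~$X$. In Sections~\ref{sec:review} and~\ref{sec:cb}, $X$ carries the metric given by the Killing form $B$ of the Lie algebra~$\fg$. The structure theory can be found in~\cite[Chapter~2]{eberlein}.

\subsection{Norms}
A point $y\in X$ determines a Cartan involution $\theta_y$ and a Euclidean norm $\abs Y_y^2=-B(Y,\theta_yY)$ on~$\fg$. This is the Hilbert--Schmidt norm of $\ad Y$. We have
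\[
\abs{\Ad(g)Y}_{gy}=\abs Y_y,\qquad \abs Y_y\le e^{d(y,y')}\abs Y_{y'},\qquad\abs{[Y,Y']}_y\le\abs Y_y\abs{Y'}_y,
\]
and the Killing field of $Y$ has length at most $\abs Y_y$ at~$y$. For a tuple $x=(x_0,\dots,x_p)$ of points we put $\abs Y_x=\max_i\abs Y_{x_i}$.

\subsection{Parallel sets}
Fix a maximal flat $\exp(\fa)o$. A \emph{singular subspace} $\fb\subset\fg$ is a conjugate of an intersection of root hyperplanes in~$\fa$; we allow $0$ and~$\fa$. Let $L$ be the centralizer of $\fb$ in~$G$, with Lie algebra~$\fl$. Then $\fb$ is the set of central elements of $\fl$ whose adjoint eigenvalues are real.

The \emph{parallel set} $Z=\{y:\theta_y|_\fb=-1\}$ is totally geodesic and splits isometrically as $\fb\times Z'$. The sets $\fb\times\{z\}$ are the orbits of $\exp\fb$ in~$Z$, and we call them \emph{$\fb$-flats}. The group $L$ is transitive on $Z$ and acts by translations on the factor~$\fb$. Let $\pi\colon X\to Z$ be the nearest point projection and $h\colon X\to\fb$ its first component. If $y$ is at distance less than $R$ from $\fb\times\{z\}$, then it is at distance less than $2R$ from $(h(y),z)$.

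Decompose $\fg=\fl\oplus\fu$, where $\fu=\bigoplus_{\alpha\in\Sigma}\fg_\alpha$ is the sum of the non-zero weight spaces of~$\fb$. This decomposition is $L$-invariant and orthogonal at every point of~$Z$. The weights have norm at most~$1$, and
\begin{equation}\label{eq:weight}
\abs Y_{(v,z)}=e^{-\alpha(v)}\abs Y_{(0,z)}\qquad(Y\in\fg_\alpha).
\end{equation}
If $\Sigma^+$ is a set of positive weights, then
\begin{equation}\label{eq:dim}
n=\dim Z+\sum_{\alpha\in\Sigma^+}\dim\fg_\alpha\ge\dim Z+\abs{\Sigma^+}.
\end{equation}

\subsection{Tuples near flats}
For $R\ge1$ let $K(R)=K^\fb(R)$ be the set of tuples contained in the open $R$-neighbourhood of some $\fb$-flat. For $\alpha\in\Sigma$ and $S\subset\Sigma^+$ put
\begin{gather*}
s_\alpha(x)=\max_i\alpha(h(x_i))-\min_i\alpha(h(x_i)),\\
K_S(R)=\{x\in K(R):s_\alpha(x)<R\text{ for all }\alpha\in S\},\\
D(R)=\bigcup_{\alpha\in\Sigma^+}K_{\{\alpha\}}(R),\qquad\cF_k(R)=\bigcup_{\dim\fb=k}K^\fb(R).
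\end{gather*}
These sets are open and closed under omitting entries. Moving the entries by at most $1$ increases the parameter $R$ by at most~$2$. If $\dim\fb=k\ge1$, then each $\ker\alpha$ is singular of dimension $k-1$. So there is a constant $C_0\geq 1$, depending only on~$G$, with
\begin{equation}\label{eq:degenerate}
D(R)\subset\cF_{k-1}(C_0R).
\end{equation}

\subsection{Averaging cochains}
A $p$-cochain on one of these sets is a Borel function of its $(p+1)$-tuples, and $\delta$ is the homogeneous coboundary. A measure written in place of an entry means that this entry is integrated. Given probability measures $\mu_y$ depending on $y\in X$, every $p$-cocycle $f$ satisfies the prism formula
\begin{equation}\label{eq:prism}
\begin{gathered}
f(\mu_{x_0},\dots,\mu_{x_p})-f(x)=\delta\cP f(x),\\
\cP f(x_0,\dots,x_{p-1})=\sum_i(-1)^if(x_0,\dots,x_i,\mu_{x_i},\dots,\mu_{x_{p-1}}),
\end{gathered}
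\end{equation}
whenever all terms are defined. For $\mu_y$ a fixed smooth radial density in the unit ball around~$y$, we write $\cS f(x)=f(\mu_{x_0},\dots,\mu_{x_p})$. This \emph{smoothing operator} commutes with $G$ and~$\delta$. The function $\cS f$ is smooth, and its derivative at $x$ is bounded by a constant times the supremum of $\abs f$ on the tuples whose entries are within distance $1$ of those of~$x$.

\section{Proof of Theorem~\ref{thm:cb}}\label{sec:cb}

Dividing by the centre and the compact factors does not change $\Hcb^*(G)$, so we may take $G$ as in Setup~\ref{setup}. Then $\Hcb^*(G)$ is computed by the bounded continuous $G$-invariant cochains on~$X$, and restriction to a lattice is injective~\cite[Sections~7.4, 8.5, 8.6]{monodbook}. Fix $m>n$. The theorem follows from the next two statements, applied with $k=r$ and a torsion-free cocompact lattice.

\begin{lemma}\label{lem:flatmates}
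There is $R$ with the following property. If $\Lambda<G$ is discrete and torsion-free, then every bounded $\Lambda$-invariant $m$-cocycle on $X$ that vanishes on $\cF_r(R)$ is the coboundary of a bounded $\Lambda$-invariant function on~$X^m$.
\end{lemma}

\begin{proposition}\label{prop:induction}
Let $0\le k\le r$ and $R\ge1$. For every bounded $G$-invariant $m$-cocycle $c$ on $X$ there is a bounded $G$-invariant cochain $b$ such that $c-\delta b$ vanishes on~$\cF_k(R)$.
\end{proposition}

\subsection{Reduction to tuples near flats}
\begin{proof}[Proof of Lemma~\ref{lem:flatmates}]
Let $\xi$ be a Weyl chamber at infinity and $F$ a maximal flat. At least one chamber $\eta$ of $F$ is opposite to~$\xi$. Each such $\eta$ determines a flat $F(\xi,\eta)$ containing both chambers. For $y\in F$, the number $\min_\eta d(y,F(\xi,\eta))$ is $G$-invariant and upper semi-continuous in $(F,y,\xi)$. Since $G$ is transitive on the pairs $(F,y)$ and the space of chambers is compact, this number is less than a constant~$R_0$. Thus every maximal flat lies in the $R_0$-neighbourhood of a bounded number of flats through~$\xi$. Moreover, the flats through $\xi$ are translates of each other under the unipotent radical of the stabilizer of~$\xi$. They therefore approach each other in the direction of~$\xi$, and the $1$-neighbourhoods of finitely many of them have a common point.

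We claim that for $p\ge1$ every integral $p$-cycle $z$ in $\cF_r(R)$ of norm at most $N$ bounds an integral chain in $\cF_r(R+R_0)$ whose norm is bounded in terms of $p$ and~$N$. Each tuple of $z$ lies in one of $N$ convex open sets $U_i$, the $R$-neighbourhoods of flats. These are covered by a bounded number of $(R+R_0)$-neighbourhoods $V_j$ of flats through~$\xi$. Span the tuples of $z$ by geodesic simplices, and subdivide barycentrically until each simplex lies in some~$V_j$. The subdivision homotopy of a simplex in $U_i$ stays in~$U_i$. Pass back to tuples of vertices and cone off from a common point of the~$V_j$. This shows that $z$ bounds a chain of tuples each of which lies in some $U_i$ or some~$V_j$.

Now keep the vertices of $z$ fixed, and replace every other point by a chosen representative of the points lying in exactly the same sets $U_i,V_j$. We obtain a filling in a complex with a bounded number of vertices. Up to relabelling there are only finitely many such complexes and cycles. The claim follows.

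Since $\Lambda$ acts freely, the claim lets us construct inductively a $\Lambda$-equivariant chain map $\varphi$ on tuples that is the identity in degrees $0$ and~$1$ and is bounded in each degree. In degree $m$ it takes values in $\cF_r(R)$, with $R$ depending only on $G$ and~$m$. The recursion $Px=x_0*(x-\varphi x-P\partial x)$ gives a bounded equivariant homotopy from $\varphi$ to the identity. A cocycle $c$ vanishing on $\cF_r(R)$ thus equals $\delta(c\circ P)$.
\end{proof}

\subsection{Primitives along one parallel set}
In this subsection and the next, we fix a singular subspace $\fb\subset\fa$.

\begin{lemma}\label{lem:parallel}
Let $S,S'\subset\Sigma^+$ and $p>\dim Z+\abs{S'}$. For every $R$ there is $R'\geq R$ with the following property. Let $f$ be a bounded $L$-invariant $p$-cocycle on $K_S(R')$ that vanishes on $K_{S\cup\{\alpha\}}(R')$ for all $\alpha\in S'$. Then on $K_S(R)$ we have $f=\delta b$, where $b$ is bounded, $L$-invariant and zero on $K_{S\cup\{\alpha\}}(R)$ for all $\alpha\in S'$.
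\end{lemma}

\begin{proof}
\emph{The case $S'=\emptyset$.} By~\eqref{eq:prism} we may replace $f$ by $\cS f$, so we assume that $f$ has bounded derivative. Put $V=\bigcap_{\alpha\in S}\ker\alpha\subset\fb$. The group $\exp V$ is central in $L$, and moving the entries of a tuple independently by $\exp V$ preserves $K_S(R')$. Apply~\eqref{eq:prism} to the averages over larger and larger balls in~$V$. The averaged cocycles and the cochains $\cP f$ are $L$-invariant, uniformly bounded and equicontinuous. Passing to a convergent subsequence, we reduce to the case that $f$ is invariant under $\exp V$ in each entry separately.

Another application of~\eqref{eq:prism} replaces $f$ by $f\circ\pi$. So we may assume that $f$ is pulled back from the homogeneous Hadamard manifold $\bar Z=(\fb/V)\times Z'$. There it is defined on all tuples of diameter less than $R'-2$, while the tuples of $K_S(R)$ project to tuples of bounded diameter.

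We finish with the usual explicit form of van Est's argument. Let $\mu_y$ be a smooth radial probability density in the unit ball around $y\in\bar Z$. For $0\le q\le p$ define $q$-forms in the variable $y$ by
\[
\omega_q(x_q,\dots,x_{p-1})=f(\mu_y,\underbrace{d\mu_y,\dots,d\mu_y}_{q},x_q,\dots,x_{p-1}).
\]
As $d\mu_y$ has total mass zero, the cocycle identity gives $\delta\omega_0=f$ and $d\omega_q=(-1)^{q+1}\delta\omega_{q+1}$. Writing $[\,\cdots]$ for geodesic simplices, put
\[
I_q=\int_{[x_0,\dots,x_q]}\omega_q(x_q,\dots,x_{p-1}),\qquad J_q=\int_{[x_0,\dots,x_q]}\delta\omega_q(x_q,\dots,x_p).
\]
Stokes' theorem gives $\delta I_q=(-1)^q(J_q-J_{q+1})$. We have $J_0=f$, and $J_p=0$ because $p>\dim\bar Z$. Hence $b=\sum_{q<p}(-1)^qI_q$ is an $L$-invariant primitive of~$f$. If $R'$ is large, it is defined and bounded on the image of $K_S(R)$.

\emph{Induction on $\abs{S'}$.} Pick $\alpha\in S'$. By induction, for any prescribed $R_1$ and large~$R'$, we have $f=\delta b$ on $K_S(R_1)$ with $b$ vanishing on $K_{S\cup\{\beta\}}(R_1)$ for all $\beta\in S'\setminus\{\alpha\}$. On $K_{S\cup\{\alpha\}}(R_1)$ the cochain $b$ is a $(p-1)$-cocycle. By induction again, if $R_1$ is large, then $b=\delta a$ on $K_{S\cup\{\alpha\}}(R)$ with $a$ vanishing on the sets $K_{S\cup\{\alpha,\beta\}}(R)$. Extend $a$ by zero. Then $b-\delta a$ is the required primitive.
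\end{proof}

\subsection{Varying the parallel set infinitesimally}\label{subsec:forms}
Assume $\fb\ne0$. Let $C^{p,q}(R)$ be the space of $L$-equivariant Borel maps $f$ from the $(p+1)$-tuples in $K(R)$ to $\Lambda^q\fu^*$ that vanish on $D(R)$ and satisfy
\begin{equation}\label{eq:growth}
\abs{f(x)(Y_1,\dots,Y_q)}\le C\,\abs{Y_1}_x\cdots\abs{Y_q}_x
\end{equation}
for some constant~$C$. Single points of $K(R)$ belong to $D(R)$, so $C^{0,q}(R)=0$.

\begin{lemma}\label{lem:weights}
Suppose that $q\ge1$ or $p>n$. For every $R$ there is $R'\geq R$ such that each $\delta$-cocycle in $C^{p,q}(R')$ restricts to a coboundary in $C^{p,q}(R)$.
\end{lemma}

\begin{proof}
For $q=0$ use~\eqref{eq:dim} and Lemma~\ref{lem:parallel} with $S=\emptyset$ and $S'=\Sigma^+$.

Let $p,q\ge1$, take $R'=R+2$, and let $f$ be a cocycle. The projections $\fg\to\fg_\alpha$ are uniformly bounded for the norms $\abs{\,\cdot\,}_x$ with $x\in K(R')$. We may therefore assume that $f$ is supported on a single summand $\fg_{\alpha_1}\wedge\dots\wedge\fg_{\alpha_q}$, and test~\eqref{eq:growth} on vectors $Y_j\in\fg_{\alpha_j}$. Put $\lambda=\alpha_1+\dots+\alpha_q$.

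\emph{The case $\lambda\ne0$.} Choose a unit vector $v\in\fb$ with $\lambda(v)\ne0$. Equivariance gives $f(\exp(v)x)=e^{-\lambda(v)}f(x)$. Formula~\eqref{eq:prism}, with $\mu_y$ the Dirac mass at $\exp(v)y$, yields $(e^{-\lambda(v)}-1)f=\delta\cP f$. Since $\exp v$ is central in $L$ and moves each point of $K(R)$ a bounded distance, $\cP f$ satisfies the equivariance and growth conditions. It vanishes on $D(R)$, since $\exp v$ preserves the $\fb$-flats and translates $h$ by~$v$. So $\cP f\in C^{p-1,q}(R)$.

\emph{The case $\lambda=0$.} Put $\ell(x)=\sum_j\max_i\bigl(-\alpha_j(h(x_i))\bigr)$. If $x$ lies in the $R$-neighbourhood of $\fb\times\{z\}$, then by~\eqref{eq:weight} the product $\prod_j\abs{Y_j}_x$ equals $e^{\ell(x)}\prod_j\abs{Y_j}_{(0,z)}$ up to a bounded factor. The number $\ell(x)$ is a monotone, positively homogeneous function of the convex hull of the points $h(x_i)$. It is translation invariant because $\lambda=0$. Translating a point at which $\alpha_1$ is maximal to the origin, we see that $\ell(x)\ge s_{\alpha_1}(x)$. So $f$ vanishes on the tuples of $K(R)$ with $\ell<1$.

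Define the barycentre of a tuple by $\beta(x)=\exp(\bar h-h(x_0))\,x_0$, where $\bar h$ is the mean of the $h(x_i)$. It is $L$-equivariant, it has $h(\beta(x))=\bar h$, and its distance from each $\fb$-flat equals that of~$x_0$. The usual recursions
\[\sd x=\beta(x)*\sd\partial x,\qquad\Theta x=\beta(x)*(x-\Theta\partial x)\]
define a subdivision operator and a homotopy with $1-\sd=\partial\Theta+\Theta\partial$. The tuples of $\sd x$ and $\Theta x$ lie in the $R$-neighbourhood of the same flat as~$x$, and their $h$-images lie in the convex hull of that of~$x$. Each simplex in the barycentric subdivision of a simplex of dimension at most $p$ lies in a homothetic copy of it with ratio $\varrho=p/(p+1)$. Hence the tuples of $\sd^tx$ satisfy $\ell\le\varrho^t\ell(x)$.

It follows that
\[b(x)=\sum_{t\ge0}f(\Theta\sd^tx)\]
is a finite sum for every $x\in K(R)$, and that $\delta b=f$. The cochain $b$ is $L$-equivariant and vanishes on $D(R)$. Writing $\ell=\ell(x)$, it satisfies~\eqref{eq:growth} because
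\[
\sum_{t:\ \varrho^t\ell\ge1}(p!)^t\,e^{\varrho^t\ell}\le e^\ell+C\ell^{C}e^{\varrho\ell}\le C'e^\ell.\qedhere
\]
\end{proof}

Choose $H\in\fb$ with $\alpha(H)\ne0$ for all $\alpha\in\Sigma$. Its centralizer is~$L$, and $Y\mapsto[Y,H]$ identifies $\fu$ with the tangent space at $H$ of the orbit $\Ad(G)H\cong G/L$. An element $f\in C^{p,q}(R)$ defines, for each tuple~$x$, a $q$-form $\tilde f(x)$ on the open set $\{\Ad(g)H:g^{-1}x\in K(R)\}$, by
\[
\tilde f(x)\bigl(\Ad(g)[Y_1,H],\dots,\Ad(g)[Y_q,H]\bigr)=f(g^{-1}x)(Y_1,\dots,Y_q).
\]
This family of forms is $G$-invariant. For smooth $f$, its exterior derivative corresponds to
\begin{align*}
df(x)(Y_0,\dots,Y_q)={}&\sum_j(-1)^j\frac d{dt}\Big|_{t=0}f\bigl(\exp(-tY_j)x\bigr)(\dots,\widehat{Y_j},\dots)\\
&+\sum_{i<j}(-1)^{i+j}f(x)\bigl([Y_i,Y_j]_\fu,\dots,\widehat{Y_i},\dots,\widehat{Y_j},\dots\bigr).
\end{align*}
On smooth cochains, $d$ commutes with $\delta$ and with $\cS$, which acts on coefficients. The Killing field of $Y_j$ has length at most $\abs{Y_j}_x$ at every entry of~$x$. So the formula and the estimates of Section~\ref{sec:review} show that $\cS$ and $d\cS$ map $C^{p,q}(R+2)$ to $C^{p,q}(R)$ and $C^{p,q+1}(R)$, respectively.

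\begin{lemma}\label{lem:zigzag}
Let $k=\dim\fb\geq 1$. For every $R$ there is $R'$ with the following property. If $c$ is a bounded $G$-invariant $m$-cocycle on $X$ that vanishes on $\cF_{k-1}(R')$, then there are smooth $f_q\in C^{m-1-q,q}(R)$, $0\le q\le m-1$, with
\[\delta f_0=\cS^mc,\qquad\delta f_q=df_{q-1}\quad(q\ge1).\]
\end{lemma}

\begin{proof}
By~\eqref{eq:degenerate}, $c$ is a cocycle in $C^{m,0}(R'/C_0)$. Lemma~\ref{lem:weights} gives a primitive~$f_0$. Replace $c$ and $f_0$ by their images under~$\cS$. Now $dc=0$ by $G$-invariance, so $df_0$ is a $\delta$-cocycle of bidegree $(m-1,1)$. Lemma~\ref{lem:weights} gives a primitive~$f_1$. Apply $\cS$ to $c,f_0,f_1$; then $\delta df_1=ddf_0=0$. Continue in this way for $m$ steps in all. At each step the parameter can be made as large as we wish by taking $R'$ large.
\end{proof}

\subsection{Comparing parallel sets}
A tuple that is long in the direction of every weight almost determines its parallel set.

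\begin{lemma}\label{lem:rigid}
Let $\fb\subset\fa$ be singular of dimension $k\ge1$, let $R\ge1$, and let $U$ be a neighbourhood of the identity in~$G$. There is $R'$ with the following property. Suppose that $x\in K^\fb(R)$ has at most $m+1$ entries and that $s_\alpha(x)\ge R'$ for all $\alpha\in\Sigma$. Then there is $l\in L$ such that every singular subspace $\fb'$ with $\dim\fb'\le k$ and $lx\in K^{\fb'}(R)$ has the form $\Ad(u)\fb$ with $u\in U$. In particular, $x\notin\cF_{k-1}(R)$.
\end{lemma}

\begin{proof}
Normalize $h(o)=0$. After translating by $L$, the tuple $x$ lies in the $R$-neighbourhood of $\exp(\fb)o$ and the $h(x_i)$ have mean zero. Suppose that $x$ also lies in the $R$-neighbourhood of a $\fb'$-flat~$F'$. The points $y_i=\exp(h(x_i))o$ are within $3R$ of~$F'$, and by convexity so is~$o$.

For $Y$ in the centralizer $\fl'$ of $\fb'$, the norm $\abs Y_y$ is constant along~$F'$. Hence $\abs Y_{y_i}\le e^{6R}\abs Y_o$. For each $\alpha\in\Sigma$ there is $i$ with $\alpha(h(x_i))\le-R'/(m+1)$. By~\eqref{eq:weight}, the $\fg_\alpha$-component of $Y$ satisfies
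\[\abs{Y_\alpha}_o\le e^{6R-R'/(m+1)}\abs Y_o.\]

Suppose there are counterexamples with $R'\to\infty$. Write $\fb'=\Ad(g)\fb_0$ with $\fb_0\subset\fa$ and $d(go,o)\le3R$. Along a subsequence, $\fb_0$ is constant and $g$ converges to some~$g_\infty$. By the last estimate, the centralizer $\fl_\infty$ of $\fb_\infty=\Ad(g_\infty)\fb_0$ is contained in~$\fl$. So $\fb$ commutes with $\fl_\infty\supset\fb_\infty$, and is therefore a central subspace of~$\fl_\infty$. Hence $\fb\subset\fb_\infty$, and equality holds by dimension. Thus $\fb'=\Ad(gg_\infty^{-1})\fb$ with $gg_\infty^{-1}\to1$, a contradiction.
\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Proposition~\ref{prop:induction}]
It suffices to find a bounded invariant primitive on $\cF_k(R)$, since we may extend it by zero. We are free to change $c$ by bounded invariant coboundaries. For $k=0$ apply Lemma~\ref{lem:parallel} with $\fb=0$ and $L=G$. Now let $k\ge1$, and assume the proposition for $k-1$ and all radii.

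For each conjugacy class of $k$-dimensional singular subspaces choose an element $H\in\fa$ as in Section~\ref{subsec:forms}. Let $\cO$ be the union of their finitely many adjoint orbits. Each $H'\in\cO$ lies in a unique $k$-dimensional singular subspace $\fb(H')$, and each such subspace meets $\cO$ in a non-empty finite set. For a tuple $x$ put
\[
\cO_x(R)=\{H'\in\cO:x\in K^{\fb(H')}(R)\},\qquad\cB_x=\{\fb(H'):H'\in\cO_x(R)\}.
\]
For $x\in\cF_k(R)$ the set $\cO_x(R)$ is non-empty, open and relatively compact in~$\cO$. Restrict an invariant measure on $\cO$ to it, normalize, and push forward. This gives a probability measure $\tau_x$ on $\cB_x$ that is equivariant and Borel in~$x$.

\medskip\noindent\emph{A retraction.}
Let $H\in\cO\cap\fa$, with centralizer~$\fl$. Choose $\eta>0$ such that distinct eigenvalues of $\ad H$ differ by more than~$5\eta$. The map $(g,E)\mapsto\Ad(g)(H+E)$ from $G\times\fl$ to $\fg$ is a submersion at $(1,0)$. Hence $H$ has a convex neighbourhood $\mathcal V_H$ in $\fg$ all of whose elements have the form $A=\Ad(g)(H+E)$, where $E\in\fl$ and the eigenvalues of $\ad E$ have modulus less than~$\eta$. Put $\ret(A)=\Ad(g)H$. Summing over the eigenvalues $\lambda$ of $\ad H$, we have
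\begin{equation}\label{eq:ret}
\ad\ret(A)=\sum_\lambda\frac{\lambda}{2\pi i}\oint_{\abs{\zeta-\lambda}=2\eta}(\zeta-\ad A)^{-1}\,d\zeta.
\end{equation}
So $\ret$ is well defined, and it extends to a smooth $G$-equivariant retraction of $\Ad(G)\mathcal V_H$ onto the orbit of~$H$.

Let $2\varepsilon$ be the minimum of $B(H-H',H-H')$ over distinct $H,H'\in\cO\cap\fa$. Call $H,H'\in\cO$ \emph{adjacent} if $\abs{B(H-H',H-H')}<\varepsilon$; this relation is $G$-invariant. Choose an identity neighbourhood $U\subset G$ so small that the following hold for all $H,H'\in\cO\cap\fa$ and $u,u'\in U$: the point $\Ad(u)H$ lies in $\mathcal V_H$, and it is adjacent to $\Ad(u')H'$ exactly when $H=H'$.

\medskip\noindent\emph{Simplices in $\cO$.}
From now on tuples have at most $m+1$ entries. Call $x\in\cF_k(R)$ \emph{wide} if $x\notin\cF_{k-1}(R_1)$. By~\eqref{eq:degenerate} and Lemma~\ref{lem:rigid}, we can fix $R_1$ so large that every wide tuple has a $G$-translate $x$ with $\cB_x\subset\Ad(U)\fb$ for some $\fb\subset\fa$.

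Let $x$ be wide and $\fb_0,\dots,\fb_q\in\cB_x$. A \emph{lift} is a tuple of pairwise adjacent points $H_j\in\cO\cap\fb_j$. By the choice of~$U$, each point of $\cO\cap\fb_j$ extends to a unique lift. So omitting an entry gives a bijection between the corresponding sets of lifts. Each lift lies in a translate of some $\mathcal V_H$, and spans the smooth simplex
\[[H_0,\dots,H_q]\colon\Delta^q\to\cO,\qquad t\mapsto H(t)=\ret\Bigl(\sum_jt_jH_j\Bigr).\]

We estimate this simplex, with constants depending only on $G$, $m$ and~$R$. Every entry $x_i$ is within $R$ of the parallel set of~$\fb_j$, on which $H_j$ has norm $B(H_j,H_j)^{1/2}$. So $\abs{H_j}_x\le C$. In~\eqref{eq:ret} the spectrum of $\ad A$ stays at distance at least $\eta$ from the contours. By Cramer's rule, the resolvents are bounded with respect to each of the norms $\abs{\,\cdot\,}_{x_i}$. Hence $H(t)$ and its first derivatives are bounded in $\abs{\,\cdot\,}_x$. The inverse of $\ad H(t)$ on its image is given by a fixed polynomial in $\ad H(t)$. Therefore the derivative in any unit direction can be written as
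\begin{equation}\label{eq:speed}
\dot H(t)=[Y,H(t)]\quad\text{with }Y\in\operatorname{im}\ad H(t)\text{ and }\abs Y_x\le C.
\end{equation}
Solve $\dot gg^{-1}=Y$, starting from the identity, along the segment from the first vertex to~$t$. This gives $g\in G$ with $H(t)=\Ad(g)H_0$ and $d(g^{-1}x_i,x_i)\le2C$ for all~$i$. So the simplex lies in $\cO_x(R_2)$, where $R_2=R+2C$.

\medskip\noindent\emph{Integrating the forms.}
Apply Lemma~\ref{lem:rigid} with radius $\max(R_1,R_2)$. We find $R_3\ge\max(R_1,R_2)$ such that
\begin{equation}\label{eq:narrow}
K^\fb(R_2)\cap\cF_{k-1}(R_1)\subset D(R_3)
\end{equation}
for all $\fb$ of dimension~$k$. By the induction hypothesis we may assume that $c$ vanishes on $\cF_{k-1}(R')$, with $R'$ as large as we like. Lemma~\ref{lem:zigzag}, applied to each orbit in $\cO$, then gives forms $\tilde f_q(x)$ on $\cO_x(R_3)$. We may also assume that $c'=\cS^mc$ vanishes on $\cF_{k-1}(R_1)$. By~\eqref{eq:prism}, $c'$ differs from $c$ by a bounded invariant coboundary.

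For $x\in\cF_k(R)$ with $m-q$ entries and $\fb_0,\dots,\fb_q\in\cB_x$, define
\[
\phi_q(x;\fb_0,\dots,\fb_q)=\text{the mean, over all lifts, of}\ \int_{[H_0,\dots,H_q]}\tilde f_q(x)
\]
if $x$ is wide, and $\phi_q=0$ otherwise. These functions are Borel and $G$-invariant. They are bounded by~\eqref{eq:growth} and~\eqref{eq:speed}. Let $\delta'$ be the coboundary in the variables~$\fb_j$. We claim that
\[
\delta\phi_0=c',\qquad\delta\phi_q=\delta'\phi_{q-1}\quad(1\le q\le m-1),\qquad\phi_{m-1}=0.
\]
The last equation holds because single points are not wide. If $x$ is not wide, then neither are its faces, and all terms vanish. If $x$ is wide, the equations follow from Lemma~\ref{lem:zigzag} and Stokes' theorem. Here we use that for a non-wide face $x'$ of $x$ the form $\tilde f_q(x')$ vanishes on $\cO_x(R_2)$, by~\eqref{eq:narrow}.

Finally, integrating the first variable $\fb_0$ against $\tau_x$ is a bounded equivariant contracting homotopy for~$\delta'$. Suppose $\delta'\phi_q=0$ with $q\ge1$. Then $\phi_q=\delta'\psi$ with $\psi$ bounded and invariant. Replace $\phi_{q-1}$ by $\phi_{q-1}-\delta\psi$. The new cochain is $\delta'$-closed and has the same image under~$\delta$. Descending from $q=m-1$, we arrive at a bounded invariant $\phi_0$ with $\delta\phi_0=c'$ that does not depend on~$\fb_0$. This is a primitive of $c'$ on $\cF_k(R)$.
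\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

By~\eqref{eq:lip} there is nothing to prove for closed~$M$, so let $M$ be non-compact. After passing to a finite cover, $\Gamma<G$ is a product of irreducible lattices, each of which is neat arithmetic or of real rank one.

\subsection{The ends}
We recall the following from Borel and Serre~\cite[\S\S7--9]{BS}; for factors of real rank one, use the usual horoball neighbourhoods of the cusps instead. The manifold $M$ is the interior of a compact manifold with corners $W=\Gamma\bs\overline X$. Let $\Delta$ be the join of the rational Tits buildings of the factors. For a factor of real rank one this means its discrete set of parabolic points.

The complex $\Delta$ has dimension $\rk_\bbQ M-1$ and is $(\rk_\bbQ M-2)$-connected. Its simplices correspond to proper parabolic subgroups of~$G$, in a $\Gamma$-equivariant way that reverses inclusions. The closed faces of codimension one form a locally finite cover of $\partial\overline X$ with contractible non-empty intersections and with nerve~$\Delta$. An invariant partition of unity subordinate to a slight thickening of this cover gives a $\Gamma$-equivariant map
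\begin{equation}\label{eq:building}
\partial\overline X\to\Delta,
\end{equation}
which is a homotopy equivalence. We fix an open collar $E=\partial W\times(0,\infty)\subset M$ with compact complement.

\subsection{Primitives on subgroups}
Let $Q<G$ be a closed subgroup with finitely many components, for example an intersection of parabolic subgroups. Let $d(Q)$ be the dimension of the symmetric space associated with a Levi factor of its Lie algebra. If $Q'\subset Q$, then $d(Q')\le d(Q)$, because Cartan decompositions of semi-simple subalgebras extend. For a parabolic subgroup $P$ with Langlands decomposition $M_PA_PN_P$ we have $n=d(P)+\dim A_P+\dim N_P$ and $\dim N_P\ge\dim A_P$. So $d(P)\le n-2$ if $P$ is proper, and $d(P)\le n-4$ if $P$ is proper and not maximal.

\begin{lemma}\label{lem:uniform}
Let $j>d(Q)$. Every bounded continuous $Q$-invariant $j$-cocycle $f$ on $X$ has a bounded continuous $Q$-invariant primitive of norm at most $C\norm f_\infty$, where $C$ depends only on $G$ and~$j$.
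\end{lemma}

\begin{proof}
Averaging over $Q/Q^\circ$, we may assume that $Q$ is connected. Its quotient $S$ by the amenable radical is connected and semi-simple, with trivial centre and no compact factors. Only finitely many such groups $S$ occur, up to isomorphism. Theorem~\ref{thm:cb} and the open mapping theorem give a uniform bound for primitives in the complexes $L^\infty(S^{*+1})^S$.

The group $Q$ acts properly on $X$ and amenably on~$S$. So $C_b(X^{*+1})$ and $L^\infty(S^{*+1})$ are strong resolutions of $\bbR$ by relatively injective $Q$-modules \cite[Sections~7.4, 7.5]{monodbook}. The contracting homotopies have norm at most~$1$, and the extensions provided by relative injectivity do not increase norms. Hence the comparison maps and homotopies given by the fundamental lemma~\cite[Section~7.2]{monodbook} have norms bounded in terms of the degree alone. They carry the bound over to $C_b(X^{*+1})^Q$.
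\end{proof}

\subsection{Cycles in the ends}
A $G$-invariant cochain on $X$ defines a singular cochain on~$M$: evaluate it on the vertices of a lifted simplex. Bounded cochains pair with $\ell^1$-chains, and coboundaries of bounded cochains vanish on $\ell^1$-cycles.

\begin{proposition}\label{prop:ends}
Let $\rk_\bbQ M\le2$, and let $c$ be a bounded continuous $G$-invariant $n$-cocycle on~$X$. Then $\langle c,y\rangle=0$ for every $\ell^1$-cycle $y$ of degree $n$ in~$E$.
\end{proposition}

\begin{proof}
If $\rk_\bbQ M=1$, then $\Delta$ is discrete. By~\eqref{eq:building}, the fundamental group of each component of $E$ maps into a proper parabolic subgroup. By Lemma~\ref{lem:uniform}, $c$ has a bounded primitive on~$E$, and we are done.

Let $\rk_\bbQ M=2$. Then $E$ is connected and $\Delta$ is a connected graph. Put $\Lambda=\pi_1(E)$, acting on $X$ through~$\Gamma$, and let $\iota\colon\widetilde E\to X$ be the equivariant lift of the inclusion. The map~\eqref{eq:building} induces a map from $\widetilde E$ to the universal cover $T$ of~$\Delta$. It is equivariant for a unique action of $\Lambda$ on the tree $T$ that covers the action on~$\Delta$. The vertices $v$ and edges $e$ of $T$ inherit parabolic subgroups $P_v$ and $P_e$, with $P_e\subsetneq P_v$ for $v\in e$. These groups contain the images of the stabilizers of $v$ and $e$ in~$\Lambda$.

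\medskip\noindent\emph{Moving the cocycle to the tree.}
We write $\delta'$ for the coboundary in edge variables. Since $d(P_v)\le n-2$ and $d(P_e)\le n-4$, Lemma~\ref{lem:uniform} provides the following uniformly bounded families of cochains on~$X$. We choose them on orbit representatives and extend them $\Lambda$-equivariantly.
\begin{itemize}
\item Primitives $a(v)$ and $b_0(e)$ of~$c$, invariant under $P_v$ and $P_e$, respectively.
\item For $v\in e$, a $P_e$-invariant primitive $a(v,e)$ of $b_0(e)-a(v)$.
\item A primitive $b_1(e,e')$ of $\delta'b_0(e,e')$, invariant under $P_e\cap P_{e'}$. If $e$ and $e'$ have a common vertex~$v$, we take $a(v,e')-a(v,e)$. Then $\delta'b_1$ vanishes on stars.
\item A primitive $b_2(e,e',e'')$ of $\delta'b_1(e,e',e'')$, invariant under $P_e\cap P_{e'}\cap P_{e''}$. On stars we take zero.
\end{itemize}
By antisymmetrizing, we arrange in turn that $b_1$ and $b_2$ are alternating in the edges. Then $f=\delta'b_2$ is a bounded equivariant alternating function of four edges, with values in the $(n-3)$-cochains on~$X$. It vanishes on stars, and $\delta f=\delta'f=0$.

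Choose a $\Lambda$-equivariant map of sets $\epsilon\colon\widetilde E\to\cE$. Let $u$ be a bounded equivariant function of $p+1$ edges with values in the $j$-cochains on~$X$. It defines a bounded singular cochain $\hat u$ on $E$, whose value on a simplex with lifted vertices $w_0,\dots,w_{p+j}$ is
\[u(\epsilon w_0,\dots,\epsilon w_p)(\iota w_p,\dots,\iota w_{p+j}).\]
We have $\delta\hat u=\widehat{\delta'u}+(-1)^p\widehat{\delta u}$. Consequently $c-\hat f=\delta(\hat b_0+\hat b_1-\hat b_2)$ on~$E$, and $\langle c,y\rangle=\langle\hat f,y\rangle$.

\medskip\noindent\emph{Applying Theorem~\ref{thm:tree}.}
We have $f\circ\Phi_1=0$ and $f\circ\partial=0$. Hence $f\circ\Phi_s=\delta'(f\circ\Psi_s)$. The function $f\circ\Psi_s$ is bounded and equivariant, and $\delta(f\circ\Psi_s)=0$. So $\widehat{f\circ\Phi_s}$ is the coboundary of a bounded cochain on $E$, and it vanishes on~$y$. As $s\to0$, these cochains remain bounded by $\norm f_\infty$ and converge pointwise to~$\hat f$. By dominated convergence, $\langle\hat f,y\rangle=0$.
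\end{proof}

\subsection{Conclusion}
By~\eqref{eq:lip} there is a Lipschitz fundamental cycle $z_0$ of $M$ with $\abs{z_0}_1<\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\rk_\bbQ M\le2$]
Let $\Vol(x_0,\dots,x_n)$ be the signed volume of the geodesic simplex. Bucher-Karlsson~\cite{bucherprop} proved that $1/\nu(X)$ is the Gromov norm of the volume class in the continuous cohomology of~$G$. After averaging over a maximal compact subgroup, this says that $1/\nu(X)$ is the infimum of $\norm c_\infty$ over all cocycles $c=\Vol+\delta b$ with $b$ continuous and $G$-invariant. Let $c$ be such a cocycle, and assume that it is bounded.

The lifted simplices of $z_0$ have bounded diameter, and $b$ is bounded on tuples of bounded diameter. Thus $\langle c,z_0\rangle=\langle\Vol,z_0\rangle$. The geodesic straightening of $z_0$ is a locally finite fundamental cycle of finite norm, with smooth and uniformly Lipschitz simplices~\cite[Section~2]{LS2}. For a compactly supported smooth function $\chi$, the integral of $\chi\,d\mathrm{vol}$ over this cycle is $\int_M\chi\,d\mathrm{vol}$. Letting $\chi$ increase to~$1$, we obtain $\langle c,z_0\rangle=\vol(M)$.

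Let $z$ be any locally finite fundamental cycle of finite norm. Write $z-z_0=\partial u$ with $u$ locally finite. Let $u_0$ be the finite part of $u$ formed by the simplices that meet $M\setminus E$. Then
\[y=z-z_0-\partial u_0=\partial(u-u_0)\]
is an $\ell^1$-cycle in~$E$. Proposition~\ref{prop:ends} gives
\[\vol(M)=\langle c,z_0\rangle=\langle c,z\rangle\le\norm c_\infty\abs z_1.\]
Taking infima over $c$ and~$z$, we get $\norm M\ge\nu(X)\vol(M)=\lipvol M\ge\norm M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\rk_\bbQ M\ge3$]
Now $\partial\overline X$ is simply connected, so $\partial W\to W$ induces an isomorphism of fundamental groups. By the mapping theorem for $\ell^1$-homology~\cite{loeh}, it induces an isomorphism in $\ell^1$-homology. Let $i_k\colon\partial W\to\partial W\times\{k\}\subset E$ be the inclusions. Then $z_0$ is $\ell^1$-homologous to $i_1y$ for some $\ell^1$-cycle $y$ in~$\partial W$.

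We push $y$ to infinity, as in L\"oh's finiteness criterion~\cite{loeh}. Write $y=\sum_{k\ge1}y_k$ with finite chains $y_k$ such that the tails $t_k=\sum_{j>k}y_j$ have summable norms. Each $\partial t_k$ is a finite chain. If $P_k$ denotes the prism operator from $i_k$ to $i_{k+1}$, then
\[
y'=i_1y+\partial\sum_kP_kt_k=\sum_ki_ky_k-\sum_kP_k\partial t_k
\]
is a locally finite cycle supported in~$E$. So $z_0-y'$ is a locally finite fundamental cycle of~$M$. It is also the boundary of an $\ell^1$-chain. Subtracting the boundaries of the finite partial sums of that chain produces fundamental cycles of arbitrarily small norm.
\end{proof}

\end{document}
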